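# On Distinguishing Quotients of Type II$_\infty$ Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A factor $M$ of type II$_\infty$ with separable predual has just one non-trivial norm-closed ideal, the ideal $J(M)$ generated by its finite projections. The quotient ${\cal C}(M)=M/J(M)$ is a simple C\*-algebra whose K-theory does not depend on $M$. It is shown, in ZFC, that ${\cal C}(M)$ nevertheless determines $M$. Each isomorphism of ${\cal C}(M)$ onto ${\cal C}(N)$ gives rise to an isomorphism of $M$ onto $N$, canonical up to approximately inner automorphisms. The former multiplies the Breuer index by the same positive number by which the latter multiplies the trace. This answers the semifinite forms of Sakai's question on coronas and of the question of Brown, Douglas and Fillmore on the index. It follows that the stable corona of an infinite-dimensional separable simple unital C\*-algebra with a unique trace and strict comparison determines, up to amplification, the II$_1$ factor which the algebra generates.

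## 1 Introduction

Quotients of infinite symmetric groups by the elements of small support were shown in [1] and [22] to retain much of the structure which appears to have been factored out. Here we take up the corresponding matter for von Neumann algebras. If $M$ is a factor of type II$_\infty$ with separable predual, the small elements are those of the *Breuer ideal* $J(M)$, the norm-closed ideal generated by the finite projections. Our subject is the C\*-algebra ${\cal C}(M)=M/J(M)$.

Two old questions apply to it. Sakai [21] asked whether a separable simple non-unital C\*-algebra is determined by its corona (its multiplier algebra modulo itself), and Elliott [7] proved this for matroid algebras. The ideal $J(M)$ is simple, though not norm separable, and its corona is ${\cal C}(M)$. So in this setting the question is whether ${\cal C}(M)$ determines $M$. Brown, Douglas and Fillmore [5] asked whether an automorphism of the Calkin algebra can reverse the Fredholm index. Breuer's index [4] on ${\cal C}(M)$ takes all real values, and on the face of it an automorphism might act on it by any additive bijection of $\mathbb R$. We settle both questions for ${\cal C}(M)$.

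Such questions are usually sensitive to set theory; see the survey [11]. The Calkin algebra has outer automorphisms under the continuum hypothesis [17], and has none under the open colouring axiom [9]. The rigidity theorems of [23] for coronas of separable algebras, and of [6] for tracial reduced products, assume forcing axioms. In the other direction, under the continuum hypothesis each separable II$_1$ factor shares its ultrapower with continuum many others [12]. We know of no earlier result recovering $M$ from ${\cal C}(M)$, with or without extra axioms.

The closest work in ZFC is that of Farah [10], which builds on Wassermann's construction [24] (see also [16]). Farah proves:

(1) normalized traces define a homomorphism onto $\ell^\infty/c_0$ from the commutant, in the Calkin algebra, of a sum of inequivalent finite-dimensional irreducible representations of a Kazhdan group;

(2) the Calkin algebra is not the stable corona of any separable unital $\cal Z$-stable algebra.

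Our Lemma 3.2 is a semifinite, operator-valued version of (1). The results for which we use it are Theorems 3.6, 4.7 and 5.3.

Throughout, $M$ and $N$ are II$_\infty$ factors with separable predual, each with a chosen trace ${\rm Tr}$, and $\|a\|_2={\rm Tr}(a^*a)^{1/2}$. We write $\pi$ for the map onto ${\cal C}(M)$ or ${\cal C}(N)$. Homomorphisms preserve adjoints but need not be unital. A free ultrafilter $U$ on $\mathbb N$ is fixed, and *most* $n$ means all $n$ in some member of $U$. The tracial ultrapower of a II$_1$ factor $M_0$ is $M_0^U$. The matrix units of $B(\ell^2)$ are $e_{ij}$, for $i,j\ge0$.

We now describe how the argument goes.

The starting point is the method of Shelah and Truss [22]. They describe a tuple in a quotient of a symmetric group by the number of its orbits of each isomorphism type, these numbers being defined up to a small total error. They reach the underlying sets by studying copies of one well understood group, $A(5)$, together with the tuples which commute with them. We replace orbits by irreducible representations, and $A(5)$ by $SL_3(\mathbb Z)$. An error of finite trace has to be shared among the $d$ coordinates of a representation of degree $d$, so its effect on the multiplicity of that representation tends to zero as $d$ grows. Moreover, whatever commutes with the group modulo $J(N)$ acts on the multiplicity spaces, up to similar errors.

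In Section 3 this turns an isomorphism $\alpha:{\cal C}(M)\to{\cal C}(N)$ into a sequence of approximate homomorphisms from $M$ to $N$, one for each representation. The index of a shift on a multiplicity space is minus the trace of a projection, and this is why $\alpha$ preserves the sign of the index.

Approximate homomorphisms can by themselves give no more than information about ultrapowers. What makes ours converge, after conjugation by unitaries, is that modulo $J(N)$ they all agree with $\alpha$ up to inner automorphisms. In Section 4 we exploit this using a theorem of Haagerup [14], and finish with intertwining arguments of the kind due to Elliott and to Gabe [13]. Section 5 transfers the result to stable coronas of C\*-algebras.

The main conclusions are thus that

$${\cal C}(M)\cong{\cal C}(N)\iff M\cong N,$$

and that the maps induced on the index by automorphisms of ${\cal C}(M)$ are exactly the multiplications by members of the fundamental group of $M$.

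## 2 The Basic Constructions

We first describe the algebra in which multiplicities will be recorded, and the maps between such algebras which we aim to extract from $\alpha$.

For $a\in M$ and $\varepsilon>0$ let $r_\varepsilon(a)$ be the trace of the spectral projection of $|a|$ for $(\varepsilon,\infty)$. We use the following standard facts (see [8]):

- $r_\varepsilon(a^*)=r_\varepsilon(a)$ and $r_{\varepsilon+\delta}(a+b)\le r_\varepsilon(a)+r_\delta(b)$;
- $r_\varepsilon(xay)\le r_\varepsilon(a)$ for contractions $x,y$;
- $\|\pi(a)\|\le\varepsilon$ if $r_\varepsilon(a)$ is finite, and $a\in J(M)$ if and only if every $r_\varepsilon(a)$ is finite.

If $\pi(a)$ is invertible, its *index* is ${\rm Tr}(\ker a)-{\rm Tr}(\ker a^*)$. By [4] this depends only on $\pi(a)$, and it identifies the group of components of the invertible group of ${\cal C}(M)$ with $\mathbb R$. An isomorphism $\alpha:{\cal C}(M)\to{\cal C}(N)$ therefore determines an additive bijection $\alpha_*$ of $\mathbb R$ with ${\rm ind}\,\alpha(u)=\alpha_*({\rm ind}\,u)$.

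**Definition 2.1** (i) $I_0(M)$ is the set of $(a_n)\in\ell^\infty(M)$ such that $r_\varepsilon(a_n)\to0$ for all $\varepsilon>0$. The set $I(M)$ is defined in the same way using limits along $U$. Both are closed ideals.

(ii) $\hat M=\ell^\infty(M)/I(M)$. We identify $M$ with the constant sequences.

(iii) $\hat\pi$ is the natural map from $\hat M$ onto the norm ultrapower ${\cal C}(M)^U$. Its kernel, which is the image of $\ell^\infty(J(M))$, is written $\hat J(M)$.

A bounded sequence whose terms have supports of bounded trace lies in $I(M)$ just when $\lim_U\|a_n\|_2=0$. In particular $e\hat Me=(eMe)^U$ for each non-zero finite projection $e\in M$.

**Lemma 2.2** *Let $\cal I$ be a norm-closed ideal in a von Neumann algebra $\cal A$.*

*(i) Projections in ${\cal A}/{\cal I}$ lift to projections.*

*(ii) If $p,q\in{\cal A}$ are projections, a partial isometry in ${\cal A}/{\cal I}$ having a preimage in $q{\cal A}p$ lifts to a partial isometry in $q{\cal A}p$.*

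*(iii) $\cal I$ is generated by its projections.*

**Proof** The characteristic function $\chi$ of $[\frac12,\infty)$ satisfies $|t-\chi(t)|\le2|t^2-t|$. For (i) take $\chi(a)$, where $a$ is a self-adjoint preimage. For (ii) take $u\chi(|a|)$, where $u|a|$ is the polar decomposition of a preimage $a\in q{\cal A}p$. For (iii), if $a\in\cal I$ then the spectral projection $p$ of $|a|$ for $(\varepsilon,\infty)$ lies in $\cal I$, and $\|a-ap\|\le\varepsilon$. □

**Lemma 2.3** *(i) If a projection $p\in\hat M$ is represented by projections $p_n$, then ${\rm Tr}\,p=\lim_U{\rm Tr}\,p_n\in[0,\infty]$ depends only on $p$. It is the same for equivalent projections, and it vanishes only for $p=0$.*

*(ii) Projections of equal finite trace are unitarily conjugate in $\hat M$. A partial isometry whose support has finite trace extends to a unitary.*

**Proof** Let $(q_n)$ also represent $p$. The meet of $p_n$ with the spectral projection of $|p_n-q_n|$ for $[0,\frac12]$ meets $1-q_n$ trivially. Hence ${\rm Tr}\,p_n\le{\rm Tr}\,q_n+r_{1/2}(p_n-q_n)$, and the limit is well defined. The rest of (i) follows from Lemma 2.2(ii) and the definition of $I(M)$.

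For (ii), two projections of equal finite trace may be represented by finite projections whose traces agree term by term. Now use the corresponding facts in $M$, and Lemma 2.2(ii). □

We write $\hat M^{\rm fin}$ for the union of the corners $p\hat Mp$ with ${\rm Tr}\,p<\infty$, and define $M^{\rm fin}$ similarly. Any finite subset of either lies in a single such corner.

**Definition 2.4** A homomorphism $\Phi:\hat M\to\hat N$ *covers* an isomorphism $\alpha:{\cal C}(M)\to{\cal C}(N)$ if

(C1) for some unitary $w\in{\cal C}(N)^U$ we have $\hat\pi\Phi(x)=w\,\alpha^U(\hat\pi x)\,w^*$ for all $x$;

(C2) for each $k\in\hat J(N)$ there is a projection $g\in\hat J(M)$ with $\Phi(1-g)k=0$;

(C3) ${\rm Tr}\,\Phi(p)=\alpha_*({\rm Tr}\,p)$ for each projection $p$ of finite trace.

**Lemma 2.5** *(i) If $\Phi$ covers $\alpha$ and $\Psi$ covers $\gamma$, then $\Psi\Phi$ covers $\gamma\alpha$. Unitary conjugates of $\Phi$ also cover $\alpha$.*

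*(ii) An isomorphism of $M$ onto $N$, applied coordinatewise, covers the isomorphism it induces on the quotients. The identity of $\hat M$ covers every inner automorphism of ${\cal C}(M)$.*

**Proof** Only (C2) needs comment. For a composite, choose $g'$ with $\Psi(1-g')k=0$, and then $g$ with $\Phi(1-g)g'=0$. Since $\Phi(1-g)\le1-g'$, we get $\Psi\Phi(1-g)k=0$. For (ii), if $k=(k_n)$ with each $k_n$ in the Breuer ideal, the spectral projections $g_n$ of $|k_n^*|$ for $(1/n,\infty)$ are finite and $(1-g)k=0$. □

**Definition 2.6** For homomorphisms $\Phi,\Psi$ with values in $\hat N$, we write $\Phi\sim\Psi$ *on* $X$ if for each finite $F\subseteq X$ there is a unitary $u\in\hat N$ with $u\Phi(x)u^*=\Psi(x)$ for all $x\in F$.

This is an equivalence relation. It is preserved when a homomorphism $\Lambda$ is applied to both sides, as one sees using the unitary $\Lambda(u)+1-\Lambda(1)$. If $X$ is a corner whose unit both maps send to a finite projection $f\in N$, then $u$ may be replaced by a unitary of $(fNf)^U$.

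## 3 Recovering multiplicity spaces from ${\cal C}(N)$

Fix an isomorphism $\alpha:{\cal C}(M)\to{\cal C}(N)$, and write $\tilde\alpha=\alpha\pi$. We shall construct a family of covers of $\alpha$.

Let $S$ be a finite symmetric generating set of $\Gamma=SL_3(\mathbb Z)$. Since $\Gamma$ has property (T) (see [3]), there is $c_0>0$ such that every unitary representation $\rho$ of $\Gamma$ satisfies

$$\sum_{s\in S}(1-\rho(s))^*(1-\rho(s))\ \ge\ c_0(1-P),\tag{$*$}$$

where $P$ is the projection onto the invariant vectors.

Let $\sigma_n$ be the representation of $\Gamma$ on the functions of sum zero on the projective plane over $\mathbb F_p$, where $p$ is the $n$th prime. The action on the plane is doubly transitive, so $\sigma_n$ is irreducible. The degrees $d_n=p^2+p$ are distinct and greater than 1. We regard $\sigma_n(\gamma)$ as a unitary matrix.

Choose isometries $v_{ni}\in M$, for $n\ge1$ and $1\le i\le d_n$, with pairwise orthogonal ranges.

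**Lemma 3.1** *There are isometries $v'_{ni}\in N$ with pairwise orthogonal ranges such that $\pi(v'_{ni})=\tilde\alpha(v_{ni})$.*

**Proof** List the $v_{ni}$ as $v_1,v_2,\dots$, and suppose that $v'_l$ has been chosen for $l<m$. Put $p=1-\sum_{l<m}v'_lv_l'^*$. By Lemma 2.2(ii), $\tilde\alpha(v_m)$ lifts to a partial isometry $t\in pN$. The projection $1-t^*t$ is finite. The projection $p-tt^*$ is infinite, since its image dominates $\tilde\alpha(v_{m+1}v_{m+1}^*)$. We obtain $v'_m$ by adding to $t$ a partial isometry from $1-t^*t$ into $p-tt^*$. □

For $x\in\ell^\infty(M)$ and $\gamma\in\Gamma$ define, with strongly convergent sums,

$$\iota(x)=\sum_{n,i}v_{ni}x_nv_{ni}^*,\qquad \rho(\gamma)=\sum_{n,i,j}\sigma_n(\gamma)_{ij}\,v_{ni}v_{nj}^*+1-\iota(1).$$

Then $\iota$ is a homomorphism, $\rho$ is a unitary representation, and their images commute. Define $\iota'$ and $\rho'$ in $N$ in the same way from the $v'_{ni}$. Finally, for $z\in N$, let

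$$E_n(z)=\frac1{d_n}\sum_i v_{ni}'^*\,z\,v'_{ni}.$$

**Lemma 3.2** *(i) The formula $E(\pi z)=(E_n(z))_n$ defines a unital completely positive map $E:{\cal C}(N)\to\ell^\infty(N)/I_0(N)$.*

*(ii) If $a\in{\cal C}(N)$ commutes with $\pi\rho'(s)$ for all $s\in S$, then $E(ab)=E(a)E(b)$ for all $b\in{\cal C}(N)$.*

**Proof** (i) Let $z\in J(N)$ be positive. Write $z=z_0+z_1$ with both terms positive, $\|z_0\|\le\varepsilon$, and ${\rm Tr}\,z_1<\infty$. Then

$$r_{2\varepsilon}(E_n(z))\le r_\varepsilon(E_n(z_1))\le\frac{{\rm Tr}\,z_1}{\varepsilon d_n}\longrightarrow0 .$$

So $E$ is well defined, and the rest is clear.

(ii) Let $N$ act on $H$, and let $\epsilon_i$ be the standard basis of $\mathbb C^{d_n}$. Define an isometry $V_n:H\to H\otimes\mathbb C^{d_n}$ by

$$V_n\xi=d_n^{-1/2}\sum_iv'_{ni}\xi\otimes\epsilon_i ,$$

so that $E_n(z)=V_n^*(z\otimes1)V_n$. By Schur's lemma the range of $V_n$ is exactly the space of invariant vectors of $\rho'\otimes\bar\sigma_n$.

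Let $a=\pi(z)$, and put $k_s=z\rho'(s)-\rho'(s)z\in J(N)$. By invariance,

$$(1-\rho'(s)\otimes\bar\sigma_n(s))(z\otimes1)V_n=(k_s\otimes\bar\sigma_n(s))V_n .$$

Apply $(*)$ to $\rho'\otimes\bar\sigma_n$, and multiply by $(z\otimes1)V_n$ on the right and by its adjoint on the left. This gives

$$0\le c_0\big(E_n(z^*z)-E_n(z)^*E_n(z)\big)\le\sum_{s\in S}E_n(k_s^*k_s).$$

By (i), $E(a^*a)=E(a)^*E(a)$. As $S$ is symmetric, the same applies to $a^*$. So $a$ lies in the multiplicative domain of $E$. □

There is no reason for $\rho'(s)$ to be a lift of $\tilde\alpha(\rho(s))$. However, the discrepancy is invisible to each individual $v'_{ni}$, and the next lemma allows us to avoid it. Call $c\in{\cal C}(N)$ *locally zero* if $\pi(v'_{ni})^*c=0$ for all $n$ and $i$.

**Lemma 3.3** *If $c$ is locally zero, there is a sequence $g=(g_n)$ of finite projections in $M$ such that $\tilde\alpha(\iota(1-g))\,c=0$.*

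**Proof** Choose $b\in M$ with $\tilde\alpha(b)=c$. Each $v_{ni}^*b$ lies in $J(M)$. So there is a finite projection $g_n$ with $\|(1-g_n)v_{ni}^*b\|\le2^{-n}/d_n$ for all $i\le d_n$. Then

$$\iota(1-g)b=\sum_{n,i}v_{ni}(1-g_n)v_{ni}^*b$$

is a norm convergent sum of members of $J(M)$. □

**Lemma 3.4** *There are a homomorphism $\Theta:\ell^\infty(M)\to\ell^\infty(N)/I_0(N)$ and unitaries $w_n\in{\cal C}(N)$ such that*

*(i) if $(y_n)$ represents $\Theta(x)$, then $\|\pi(y_n)-w_n\tilde\alpha(x_n)w_n^*\|\to0$;*

*(ii) for each $k\in\ell^\infty(J(N))$ there is a sequence $h$ of finite projections in $M$ with $\Theta(1-h)k=0$.*

**Proof** Put $c_s=\tilde\alpha(\rho(s))-\pi\rho'(s)$. We have $v_{ni}^*\rho(s)=\sum_j\sigma_n(s)_{ij}v_{nj}^*$, and similarly for $\rho'$. So each $c_s$ is locally zero. Apply Lemma 3.3 to $\sum_sc_sc_s^*$ to obtain $g$. Since $c_s^*=c_{s^{-1}}$, the projection $\tilde\alpha(\iota(1-g))$ annihilates every $c_s$ on both sides.

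Choose isometries $t_n\in M$ with $t_nt_n^*=1-g_n$, and let

$$\kappa(x)=\tilde\alpha(\iota(txt^*)).$$

This element commutes with $\tilde\alpha(\rho(s))$ and annihilates $c_s$ on both sides. It therefore commutes with $\pi\rho'(s)$. By Lemma 3.2, $\Theta=E\kappa$ is a homomorphism.

(i) The elements $w_n=\tilde\alpha(t_n)$ are unitary. If $z$ lifts $\kappa(x)$, then Lemma 3.1 gives $\pi E_n(z)=\tilde\alpha(t_nx_nt_n^*)$ exactly. Any other representative of $\Theta(x)$ differs from $(E_n(z))$ by a member of $I_0(N)$.

(ii) The element $c=\pi\iota'(k)$ is locally zero, and $E(c)=k$. Choose $g'$ for $c$ by Lemma 3.3. Let $h_n$ be the range projection of $t_n^*g'_n$, which is finite. Then $t(1-h)t^*\le1-g'$, so $\kappa(1-h)c=0$. Now apply $E$ and use Lemma 3.2(ii). □

For a strictly increasing sequence $\nu=(n_j)$, let $\Theta_\nu:\ell^\infty(M)\to\hat N$ be obtained from $\Theta$ by keeping only the coordinates $n_1,n_2,\dots$ of its values.

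**Lemma 3.5** *Let $p=(p_n)$ be a sequence of projections in $M$, with $p_{n_j}$ finite for most $j$. Then*

$${\rm Tr}\,\Theta_\nu(p)=\lim_{j\to U}\alpha_*({\rm Tr}\,p_{n_j}).$$

**Proof** Replacing $p$ by an equivalent projection, we may suppose that every $1-p_n$ is infinite. Choose isometries $b_n$ with $b_nb_n^*=1-p_n$.

By Lemma 2.2, represent $\Theta_\nu(1)$ by projections $P_j$, and $\Theta_\nu(b)$ by partial isometries $T_j\in P_jNP_j$. Then $(P_j-T_j^*T_j)$ represents $0$, and $(P_j-T_jT_j^*)$ represents $\Theta_\nu(p)$.

For most $j$, the element $\pi(b_{n_j})$ is unitary of index $-{\rm Tr}\,p_{n_j}$. By Lemma 3.4(i), for most $j$ the projection $1-P_j$ is finite, and $\pi(T_j)$ is at distance less than 1 from a unitary of index $-\alpha_*({\rm Tr}\,p_{n_j})$. Computing the index of $T_j$ from its kernel and cokernel, we get

$$\alpha_*({\rm Tr}\,p_{n_j})={\rm Tr}(P_j-T_jT_j^*)-{\rm Tr}(P_j-T_j^*T_j).$$

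The result follows from Lemma 2.3(i). □

**Theorem 3.6** *The map $\alpha_*$ is multiplication by a positive real number $\lambda$. For each strictly increasing $\nu=(n_j)$, the formula*

$$\Phi_\nu((x_{n_j})_j)=\Theta_\nu(x)\qquad(x\in\ell^\infty(M))$$

*defines a cover of $\alpha$.*

**Proof** Taking $p$ constant in Lemma 3.5 shows that $\alpha_*(r)\ge0$ for $r\ge0$. An additive bijection with this property is multiplication by some $\lambda>0$.

The sequences $x$ with $(x_{n_j})\in I(M)$ form a closed ideal of $\ell^\infty(M)$. By Lemmas 3.5 and 2.3(i), $\Theta_\nu$ kills each of its projections. By Lemma 2.2(iii) it kills the ideal, so $\Phi_\nu$ is well defined. Conditions (C1) and (C2) follow from Lemma 3.4, and (C3) from Lemma 3.5. □

## 4 Recovering $M$ from ${\cal C}(M)$

The main step is to show that all covers of $\alpha$ are related by $\sim$. We use the following result of Haagerup [14, Theorem 4.2].

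**Theorem 4.1** *Let $(M_0,\tau)$ be a II$_1$ factor. For each $r\in\mathbb N$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $u^1,\dots,u^r,v^1,\dots,v^r$ be unitaries of $M_0$. Suppose that some sequence $(\xi_i)$ in $M_0$ satisfies*

$$\sum_i\xi_i^*\xi_i=\sum_i\xi_i\xi_i^*=1,\qquad\sum_i\|u^l\xi_i-\xi_iv^l\|_2^2<\delta\quad(l\le r).$$

*Then there is a unitary $w\in M_0$ with $\|u^lw-wv^l\|_2<\varepsilon$ for all $l\le r$.*

An *averaging map* on $M_0$ will mean a map $\varphi(y)=\sum_i\xi_i^*y\xi_i$, where $\xi_i\in M_0$ and $\sum_i\xi_i^*\xi_i=1$. These maps form a convex set.

**Lemma 4.2** *Let $\varphi$ be an averaging map with $\|\tau\varphi-\tau\|\le\delta$, and suppose that $\|\varphi(u^l)-v^l\|_2\le\delta$ for $l\le r$, where the $u^l,v^l$ are unitaries. Then the hypothesis of Theorem 4.1 holds with $16\delta$ in place of $\delta$.*

**Proof** For $u=u^l$ and $v=v^l$ we have

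$$\sum_i\|u\xi_i-\xi_iv\|_2^2=2\,{\rm Re}\,\tau\big(v^*(v-\varphi(u))\big)\le2\delta .$$

The density of $\tau\varphi$ is $h=\sum_i\xi_i\xi_i^*\in L^1(M_0)$, so $\|h-1\|_1\le\delta$. Put $\xi'_i=\max(h,1)^{-1/2}\xi_i$. Then

$$\sum_i\xi_i'^*\xi'_i\le1,\qquad\sum_i\xi'_i\xi_i'^*=\min(h,1),\qquad\sum_i\|\xi_i-\xi'_i\|_2^2=\tau\big((h^{1/2}-1)_+^2\big)\le\delta .$$

The positive elements $a=1-\sum\xi_i'^*\xi'_i$ and $b=1-\sum\xi'_i\xi_i'^*$ have the same trace, which is at most $\delta$.

As in [15], take a maximal family of non-zero $\zeta_i$ with $\sum\zeta_i^*\zeta_i\le a$ and $\sum\zeta_i\zeta_i^*\le b$. It is countable, and the two remainders have equal trace. If they were non-zero they would dominate multiples of equivalent non-zero projections, contrary to maximality. So equality holds in both places.

The $\xi'_i$ and $\zeta_i$ together form the required sequence, since $(\sqrt{2\delta}+2\sqrt\delta)^2+4\delta<16\delta$. □

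**Lemma 4.3** *Let $\beta$ cover the identity of ${\cal C}(M)$. Suppose that $\beta(e)=e$, where $e\in M$ is a non-zero finite projection, and put $M_0=eMe$. For each finite $F\subseteq\ell^\infty(M_0)$ there are averaging maps $\varphi_n$ on $M_0$ such that $(\varphi_n(y_n))_n$ represents $\beta(y)$ for all $y\in F$.*

**Proof** We may suppose that $F$ contains the unit of $\ell^\infty(M_0)$. Write $M=M_0\bar\otimes B(\ell^2)$ with $e=1\otimes e_{00}$. For $y\in F$, let $y\otimes1\in\hat M$ be the class of $(y_n\otimes1)$. Let $a\in\hat M$ lift the unitary in (C1). Then

$$k_y=\beta(y\otimes1)-a(y\otimes1)a^*\in\hat J(M).$$

Applying (C2) to $\sum_yk_yk_y^*$, we find finite projections $g_n$ with $\beta(1-g)k_y=0$ for all $y\in F$.

Since $\sum_j\|g_n(1\otimes e_{j0})\|_2^2={\rm Tr}\,g_n<\infty$, we may choose $j(n)$ so that $t=(1\otimes e_{j(n)0})_n$ satisfies $gt=0$ in $\hat M$. Thus $\beta(t)^*k_y=0$. Also $t^*(y\otimes1)t=y$. So $W=a^*\beta(t)$ satisfies

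$$W^*(y\otimes1)W=\beta(t)^*\beta(y\otimes1)\beta(t)=\beta(y)\qquad(y\in F).$$

In particular $W^*W=e$. Represent $W$ by partial isometries $W_n\in Me$. The traces of $e-W_n^*W_n$ tend to zero along $U$, so we may enlarge the $W_n$ to make $W_n^*W_n=e$. Writing $W_n=\sum_i\xi_{ni}\otimes e_{i0}$, we see that $\varphi_n(x)=W_n^*(x\otimes1)W_n$ is an averaging map. These maps are as required. □

The maps just found need not come close to preserving the trace. We correct this by convexity, using the fact that $F$ may consist of arbitrary sequences.

**Lemma 4.4** *If $\beta$ covers the identity of ${\cal C}(M)$, then $\beta\sim{\rm id}$ on $\hat M^{\rm fin}$.*

**Proof** By Lemma 2.3(ii) it is enough to consider a corner $e\hat Me=M_0^U$, where $e\in M$ is finite and $M_0=eMe$. We scale the trace so that ${\rm Tr}\,e=1$. By (C3) and Lemma 2.3(ii) we may conjugate $\beta$ so that $\beta(e)=e$. Then $\beta$ preserves the trace $\tau$ of $M_0^U$, as a II$_1$ factor has only one tracial state.

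It suffices to treat finitely many unitaries $u^1,\dots,u^r$ of $M_0^U$. Represent $u^l$ and $\beta(u^l)$ by sequences of unitaries $(u^l_n)$ and $(v^l_n)$. Given $\delta>0$, let $K_n$ be the convex set of averaging maps $\varphi$ with $\|\varphi(u_n^l)-v_n^l\|_2\le\delta$ for all $l$.

We claim that for most $n$ some $\varphi\in K_n$ satisfies $\|\tau\varphi-\tau\|\le\delta$. If not, the Hahn–Banach theorem in the predual of $M_0$ provides, for most $n$, a contraction $y_n\in M_0$ such that

$${\rm Re}\big(\tau\varphi(y_n)-\tau(y_n)\big)\ge\delta\qquad\text{for all }\varphi\in K_n .$$

(Take $y_n=0$ if $K_n$ is empty, and also for the remaining $n$.) Apply Lemma 4.3 to $u^1,\dots,u^r,y$. The resulting $\varphi_n$ lie in $K_n$ for most $n$. But

$$\lim_U\tau\varphi_n(y_n)=\tau\beta(y)=\lim_U\tau(y_n).$$

This contradiction proves the claim.

As $\delta$ was arbitrary, Lemma 4.2 and Theorem 4.1 give

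$$\lim_U\ \inf_w\ \max_l\|u_n^lw-wv_n^l\|_2=0,$$

where $w$ ranges over the unitaries of $M_0$. So the tuples $(u^l)$ and $(\beta(u^l))$ are conjugate in $M_0^U$. □

**Corollary 4.5** *If $\Phi_1$ and $\Phi_2$ cover the same isomorphism $\alpha$, then $\Phi_1\sim\Phi_2$ on $\hat M^{\rm fin}$.*

**Proof** By Theorem 3.6, $\alpha^{-1}$ has a cover $\Psi$. Both $\Psi\Phi_2$ and $\Phi_1\Psi$ cover identity maps, and by (C3) $\Phi_2$ maps $\hat M^{\rm fin}$ into $\hat N^{\rm fin}$. Two applications of Lemma 4.4 give $\Phi_1\sim\Phi_1\Psi\Phi_2\sim\Phi_2$. □

Now fix $\alpha$, and let $\lambda$ be as in Theorem 3.6. Choose non-zero finite projections $e\in M$ and $f\in N$ with ${\rm Tr}\,f=\lambda\,{\rm Tr}\,e$, and put $M_0=eMe$ and $N_0=fNf$. In these corners we use normalized traces, so that unital homomorphisms between them and their ultrapowers are isometric for $\|\cdot\|_2$. The next proof follows the reparametrization argument of [13].

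**Lemma 4.6** *There is a unital homomorphism $\psi:M_0\to N_0$ such that $\Phi\sim\psi$ on $M_0$ for every cover $\Phi$ of $\alpha$.*

**Proof** Represent the image under $\Theta$ of the constant sequence $e$ by projections $f_n$. Lemma 3.5 applies to every subsequence, so ${\rm Tr}\,f_n\to{\rm Tr}\,f$. Altering $(f_n)$ by a member of $I_0(N)$, we may suppose that every $f_n$ has the same trace as $f$. After conjugating $\Theta$ by a sequence of unitaries, we may then suppose that $f_n=f$.

For $x\in M_0$ represent the image of the constant sequence $x$ by a bounded sequence $(\theta_n(x))$ in $N_0$. Thus $\Phi_\nu(x)=(\theta_{n_j}(x))_j$ for every $\nu$. For finite $F\subseteq M_0$ let

$$d_F(m,n)=\inf_u\ \max_{x\in F}\|u\theta_m(x)u^*-\theta_n(x)\|_2 ,$$

where $u$ ranges over the unitaries of $N_0$. Then $d_F(m,n)\to0$ as $m,n\to\infty$. For otherwise $d_F(m_j,n_j)$ would be bounded away from zero for two strictly increasing sequences $\mu=(m_j)$ and $\nu=(n_j)$. This would contradict $\Phi_\mu\sim\Phi_\nu$.

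Take finite sets $F_1\subseteq F_2\subseteq\cdots$ whose union $D$ is $\|\cdot\|_2$-dense in $M_0$. Choose $\nu=(n_j)$ with $d_{F_j}(n_j,n_{j+1})<2^{-j}$. Then choose unitaries $u_j\in N_0$ inductively so that $u_j\theta_{n_j}(x)u_j^*$ is $\|\cdot\|_2$-Cauchy for each $x\in D$.

Let $\psi:M_0\to N_0^U$ be $\Phi_\nu$ conjugated by $(u_j)$. It maps $D$ into $N_0$, which is $\|\cdot\|_2$-closed in $N_0^U$. So it maps all of $M_0$ into $N_0$. The statement about arbitrary covers follows from Corollary 4.5. □

An automorphism of $M$ is *approximately inner* if, on each finite subset of $M^{\rm fin}$, it can be approximated arbitrarily well in $\|\cdot\|_2$ by inner automorphisms. Equivalently, it is related by $\sim$ to the identity on $M^{\rm fin}$. These automorphisms form a normal subgroup $\overline{\rm Inn}(M)$.

**Theorem 4.7** *Let $M,N$ be II$_\infty$ factors with separable predual, and let $\alpha:{\cal C}(M)\to{\cal C}(N)$ be an isomorphism. Then there is an isomorphism $\theta:M\to N$ such that $\Phi\sim\theta$ on $M^{\rm fin}$ for every cover $\Phi$ of $\alpha$. It is unique up to an approximately inner automorphism. It satisfies ${\rm Tr}\circ\theta=\lambda\,{\rm Tr}$, where $\alpha$ multiplies the index by $\lambda$.*

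**Proof** Let $\Phi,\Psi$ cover $\alpha,\alpha^{-1}$. Let $\psi:M_0\to N_0$ and $\psi':N_0\to M_0$ be the corresponding maps from Lemma 4.6. On $M_0$ we have

$$\psi'\psi\sim\Psi\psi\sim\Psi\Phi\sim{\rm id},$$

and likewise $\psi\psi'\sim{\rm id}$ on $N_0$. Thus both composites are pointwise $\|\cdot\|_2$-limits of inner automorphisms.

We now carry out Elliott's intertwining argument. Choose alternately unitary conjugates $\psi_k$ of $\psi$ and $\psi'_k$ of $\psi'$, and increasing finite sets $F_k\subseteq M_0$ and $G_k\subseteq N_0$ with dense unions, so that $\psi_k(F_k)\subseteq G_k$, $\psi'_k(G_k)\subseteq F_{k+1}$, and

$$\|\psi'_k\psi_k(x)-x\|_2<2^{-k}\quad(x\in F_k),\qquad\|\psi_{k+1}\psi'_k(y)-y\|_2<2^{-k}\quad(y\in G_k).$$

Then $\|\psi_{k+1}(x)-\psi_k(x)\|_2<2^{1-k}$ on $F_k$, and similarly for the $\psi'_k$ on $G_k$. All these maps are isometric, so they converge pointwise to mutually inverse isomorphisms. The limit $\theta_0$ of the $\psi_k$ satisfies $\theta_0\sim\psi\sim\Phi$ on $M_0$.

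Write $M=M_0\bar\otimes B(\ell^2)$ and $N=N_0\bar\otimes B(\ell^2)$, with $e$ and $f$ as the first corners, and let $\theta=\theta_0\otimes{\rm id}$. This multiplies the trace by $\lambda$.

It remains to see that $\Phi\sim\theta$ on any other finite corner $e'Me'$. Let $F$ be a finite subset of this corner containing $e'$. Choose $a_1,\dots,a_m\in eMe'$ with $\sum a_i^*a_i=e'$. Let $u$ be a unitary conjugating $\Phi$ to $\theta$ on the elements $a_ixa_j^*\in M_0$, for $x\in F$. Then $v=\sum_i\theta(a_i^*)\,u\,\Phi(a_i)$ satisfies

$$v^*v=\Phi(e'),\qquad v\Phi(x)v^*=\theta(x)\quad(x\in F),$$

and $v$ extends to a unitary by Lemma 2.3(ii). Uniqueness is immediate from the transitivity of $\sim$. □

**Corollary 4.8** *(i) ${\cal C}(M)\cong{\cal C}(N)$ if and only if $M\cong N$.*

*(ii) An additive bijection of $\mathbb R$ is induced on the index by some automorphism of ${\cal C}(M)$ if and only if it is multiplication by a member of the fundamental group of $M$.*

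*(iii) The assignment $\alpha\mapsto\theta$ defines a homomorphism of ${\rm Out}\,{\cal C}(M)$ onto ${\rm Aut}(M)/\overline{\rm Inn}(M)$. If every approximately inner automorphism of $M$ is inner, then ${\rm Out}(M)$ is a retract of ${\rm Out}\,{\cal C}(M)$.*

**Proof** Parts (i) and (ii) follow at once, the fundamental group being the set of factors by which automorphisms of $M$ scale the trace.

For (iii), if $\Phi\sim\theta$ and $\Psi\sim\theta'$ on $M^{\rm fin}$, then $\Psi\Phi\sim\Psi\theta\sim\theta'\theta$ there. So by Lemma 2.5(i) the assignment is multiplicative. By Lemma 2.5(ii) it kills inner automorphisms, and it sends the automorphism induced by $\theta$ back to the class of $\theta$. □

## 5 The case of stable coronas and conclusions

Let $\cal K$ be the compact operators on $\ell^2$. For a unital C\*-algebra $A$, write ${\cal M}(A\otimes{\cal K})$ for the multiplier algebra of $A\otimes\cal K$, and ${\cal Q}(A\otimes{\cal K})$ for its corona.

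In this section a *factorial pair* $(A,\tau)$ consists of a unital C\*-algebra and a tracial state whose GNS representation generates a II$_1$ factor $A_\tau$ with separable predual. We put $M=A_\tau\bar\otimes B(\ell^2)$, with ${\rm Tr}(1\otimes e_{00})=1$, and $P_m=1\otimes\sum_{j<m}e_{jj}$.

The representation of $A\otimes\cal K$ extends to a homomorphism $\eta:{\cal M}(A\otimes{\cal K})\to M$, which sends $A\otimes\cal K$ into $J(M)$. So it induces a homomorphism

$$q:{\cal Q}(A\otimes{\cal K})\to{\cal C}(M).$$

**Lemma 5.1** *The map $q$ is onto.*

**Proof** Let $a\in M$ be a contraction. Choose $0=m_0<m_1<\cdots$ so that

$$\|(1-P_{m_{k+1}})aP_{m_k}\|_2+\|P_{m_k}a(1-P_{m_{k+1}})\|_2\le2^{-k},$$

and put $Q_k=P_{m_{k+1}}-P_{m_k}$. Then $a-\sum_{|k-l|\le1}Q_kaQ_l$ has finite 2-norm.

By Kaplansky's density theorem there are contractions $b_{kl}\in Q_k(A\otimes{\cal K})Q_l$ with $\|\eta(b_{kl})-Q_kaQ_l\|_2\le2^{-k}$. The sum $b=\sum_{|k-l|\le1}b_{kl}$ converges strictly to a multiplier. Now $\eta(b)-a$ has finite 2-norm, and so lies in $J(M)$. □

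Say that $(A,\tau)$ *has comparison* if, whenever $b\in A\otimes\cal K$ is positive and the support of $\eta(b)$ has trace greater than 1, there is $y\in A\otimes\cal K$ with $y^*by=1\otimes e_{00}$. This holds if $A$ is simple, has $\tau$ as its only tracial state, and has strict comparison of positive elements by traces. In particular it holds if $A$ is itself a II$_1$ factor. The next lemma is essentially due to Rørdam [20]; we include a proof in the form we need.

**Lemma 5.2** *If $(A,\tau)$ has comparison, then every proper ideal of ${\cal Q}(A\otimes{\cal K})$ is contained in the kernel of $q$.*

**Proof** Let $a$ be a positive multiplier with $\|\pi\eta(a)\|>\varepsilon>0$. We show that its image generates the whole corona as an ideal.

For each $m$, the positive part of $\eta((1-P_m)a(1-P_m))-\varepsilon$ has infinite trace. By lower semicontinuity of the trace, for large $m'$ the projection $Q=P_{m'}-P_m$ is such that the support of $\eta((QaQ-\varepsilon)_+)$ has trace greater than 1. So, given $k$, there is $y\in(A\otimes{\cal K})(1\otimes e_{kk})$ with $y^*(QaQ-\varepsilon)_+y=1\otimes e_{kk}$. Let $x=\phi(QaQ)y$, where $\phi(t)=((t-\varepsilon)_+/t)^{1/2}$ and $\phi(0)=0$. Then

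$$x=Qx,\qquad x^*ax=1\otimes e_{kk},\qquad\|x\|^2\le1/\varepsilon .$$

Carry this out for $k=0,1,\dots$, obtaining $x_k$ from $m_k<m'_k$. Since $aP_m\in A\otimes\cal K$ for all $m$, we may choose $m_k\ge m'_{k-1}$ so large that $\|(1-P_{m_k})aP_{m'_{k-1}}\|\le2^{-k}$. Then $x=\sum_kx_k$ converges strictly to a multiplier, and $x^*ax-1$ is a norm convergent sum of members of $A\otimes\cal K$. □

**Theorem 5.3** *Let $(A,\tau)$ and $(B,\tau')$ be factorial pairs, the second having comparison. If ${\cal Q}(A\otimes{\cal K})\cong{\cal Q}(B\otimes{\cal K})$, then $A_\tau$ is isomorphic to the amplification $(B_{\tau'})^\lambda$, for some $\lambda>0$ satisfying $\lambda\,\tau(K_0(A))=\tau'(K_0(B))$.*

**Proof** Let $M$ and $N$ be the associated II$_\infty$ factors. By Lemma 5.1, ${\cal C}(M)$ is a simple quotient of the first corona. By Lemmas 5.1 and 5.2, the only simple quotient of the second is ${\cal C}(N)$. So the given isomorphism induces an isomorphism $\alpha:{\cal C}(M)\to{\cal C}(N)$, and Theorem 4.7 applies.

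The boundary map from $K_1({\cal Q}(A\otimes{\cal K}))$ to $K_0(A)$ is bijective. By its naturality, the image of this $K_1$-group in $K_1({\cal C}(M))=\mathbb R$ is $\tau(K_0(A))$. The same holds for $B$, and $\alpha_*$ carries the one image onto the other. □

**Further remarks**

For II$_1$ factors $M_0$ and $N_0$ with separable predual, Theorem 5.3 shows that the simple $\sigma$-unital algebras $M_0\otimes\cal K$ and $N_0\otimes\cal K$ are isomorphic as soon as their coronas are.

It also applies to many separable algebras. If $G$ is a non-elementary torsion-free hyperbolic group, then $C^*_r(G)$ is simple, has a unique trace, and has strict comparison [2]. Its stable corona therefore determines $L(G)$ up to amplification. In particular it is not the stable corona of any separable, simple, unital, infinite-dimensional nuclear algebra with a tracial state, since an extreme trace on such an algebra gives the hyperfinite factor.

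We have not settled Sakai's question for separable algebras in general, since Theorem 5.3 recovers only the weak closure. Nor do we claim in Theorem 4.7 that $\alpha$ is itself induced by $\theta$. In view of [17], that should not be expected in ZFC.

**Conclusions**

For II$_\infty$ factors with separable predual, the classification of the algebras ${\cal C}(M)$ is the same problem as the classification of the factors, and no assumption beyond ZFC is needed for this. For example, if $R$ is the hyperfinite II$_1$ factor, then ${\cal C}(R\bar\otimes B(\ell^2))$ arises from no other such factor. Taking $N=M^{\rm op}$, we also see that ${\cal C}(M)$ is isomorphic to its opposite just when $M$ is.

No automorphism of any ${\cal C}(M)$ reverses the index, or acts on it discontinuously. Whether the index can be rescaled depends on the factor. For $R\bar\otimes B(\ell^2)$ every positive scaling occurs. For $L(\mathbb Z^2\rtimes SL_2(\mathbb Z))\bar\otimes B(\ell^2)$, whose fundamental group is trivial by [18] (see also [19]), every automorphism of the quotient preserves the index.
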